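\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\title{A criterion for the convergence of Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary convergent sequence $f_n\to f_0$ of rational maps of degree $d\geq2$, we give a necessary and sufficient condition for the Hausdorff convergence $J(f_n)\to J(f_0)$. It consists of
\begin{itemize}
\item the convergence of a Brjuno sum at each Siegel disk, and along invariant curves in each Herman ring, and
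\item the divergence of the real parts of certain sums of holomorphic indices at each parabolic point.
\end{itemize}
This removes both hypotheses from a recent theorem of X.~Wang. We also show that the depth to which the Julia sets enter a Siegel disk is comparable to the jump of the Brjuno sum.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

Let $f_n\to f_0$ in the space ${\rm Rat}_d$ of rational maps of degree $d\geq2$. By work of Douady, Yin and Wu \cite{D,Y,Wu}, the Julia sets $J(f_n)$ converge to $J(f_0)$ for every such sequence exactly when $f_0$ has no parabolic cycle, no Siegel disk and no Herman ring. For all other maps $f_0$, the answer depends on the sequence. Wang \cite[Theorem 1.3]{Wa} recently found the answer under two hypotheses: $f_0$ has no rotation domain, and each parabolic point splits in a special way. Here we find it for every map $f_0$ and every sequence.

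An example shows what happens at a rotation domain. For $|\lambda|\leq1$, let $\epsilon_k(\lambda)$ be the distance from $\lambda$ to the set of roots of unity of order at most $2^k$, and put
$$B_\ell(\lambda)=\sum_{k\geq\ell}2^{-k}\log\frac{2}{\epsilon_k(\lambda)}\in[0,+\infty],\qquad B=B_0.$$
For real $\theta$, the sum $B(e^{2\pi i\theta})$ is finite exactly when $\theta$ is a Brjuno number. We say that $\lambda_n\to\lambda_0$ {\it in the Brjuno sense} if
$$\lambda_n\to\lambda_0,\qquad |\lambda_n|\leq1\text{ for large }n,\qquad B(\lambda_n)\to B(\lambda_0)<+\infty.$$

\begin{thm}\label{cubic}
Let $f_n(z)=\lambda_nz+a_nz^2+z^3$, where $(\lambda_n,a_n)\to(\lambda_0,a_0)$. Assume that $0$ is a Siegel point of $f_0$, and that $f_0$ has no other indifferent cycle. Then
$$J(f_n)\to J(f_0)\Longleftrightarrow\lambda_n\to\lambda_0\text{ in the Brjuno sense}.$$
\end{thm}

The parameters $a_n$ play no role. For $\lambda_nz+z^2$ with $|\lambda_n|=1$, the analogous statement follows from the continuity theorem of Buff and Ch\'eritat \cite{BC}.

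The general criterion has one condition for each of the three sources of discontinuity. Let $\zeta$ be the center of a Siegel disk of $f_0$ of period $p$. Let $\zeta_n\to\zeta$ be the nearby fixed point of $f_n^p$, and let $\lambda_n$ be its multiplier.
\begin{itemize}
\item[(S)] $\lambda_n\to\lambda_0$ in the Brjuno sense.
\end{itemize}
Let $H$ be a Herman ring of $f_0$ of period $p$, on which $f_0^p$ has rotation number $\theta_0$.
\begin{itemize}
\item[(H)] For large $n$ there are Jordan curves $\Gamma_n=f_n^p(\Gamma_n)$, essential in $H$ and contained in a fixed compact subset of $H$, whose rotation numbers $\theta_n$ satisfy $e^{2\pi i\theta_n}\to e^{2\pi i\theta_0}$ in the Brjuno sense.
\end{itemize}
Finally, let $\zeta$ be a parabolic point of $f_0$, and let $l\geq1$ be minimal with $f_0^l(\zeta)=\zeta$ and $(f_0^l)'(\zeta)=1$. In a local coordinate, take a sufficiently small round disk $D$ centered at $\zeta$, and consider Buff's vector field (see \cite{PZ})
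$$X_n(z)=(f_n^l(z)-z)\,\frac{\log (f_n^l)'(z)}{(f_n^l)'(z)-1}.$$
A {\it chord} is a trajectory of one of the fields $e^{i\phi}X_n$, $\phi\in\mathbb R$, which begins and ends on $\partial D$ and otherwise runs in $D$. It cuts $D$ into two parts. Let $\mathcal S_n$ be the collection of non-empty proper subsets of the set of fixed points of $f_n^l$ in $D$ which are cut off by a chord. Write $\iota(f,\sigma)$ for the holomorphic index, the residue of $dz/(z-f(z))$ at $\sigma$.
\begin{itemize}
\item[(P)] $\displaystyle\inf_{S\in\mathcal S_n}\Big|\Re\sum_{\sigma\in S}\iota(f_n^l,\sigma)\Big|\to+\infty$, where $\inf\emptyset=+\infty$.
\end{itemize}

\begin{thm}\label{main}
Let $f_n\to f_0$ in ${\rm Rat}_d$. Then $J(f_n)\to J(f_0)$ if and only if {\rm(S)} holds at every Siegel disk, {\rm(H)} at every Herman ring, and {\rm(P)} at every parabolic point of $f_0$.
\end{thm}

To compare this with \cite{Wa}, recall two notions. The convergence $f_n\to f_0$ is {\it horocyclic} if, at each parabolic point, the multipliers $\mu$ of the simple fixed points of $f_n^l$ in $D$ satisfy $\min|\Re(1/(1-\mu))|\to+\infty$. The sequence is a {\it $*$-sequence} if each parabolic point splits into simple fixed points of $f_n^l$, of which exactly one is attracting or exactly one is repelling. McMullen \cite{Mc} obtained the convergence of Julia sets for horocyclic perturbations of geometrically finite maps which preserve critical relations. Wang proved that horocyclic convergence is necessary when no parabolic point remains after the splitting. He also proved that it is sufficient for $*$-sequences when $f_0$ has no rotation domain \cite[Theorems 1.2 and 1.3]{Wa}. Both results extend as follows.

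\begin{thm}\label{star}
Let $f_n\to f_0$ in ${\rm Rat}_d$. If $J(f_n)\to J(f_0)$, then $f_n\to f_0$ horocyclically. For a $*$-sequence, $J(f_n)\to J(f_0)$ if and only if $f_n\to f_0$ horocyclically and {\rm(S)}, {\rm(H)} hold at all rotation domains.
\end{thm}

The conditions act independently of one another. We say that an open subset $U$ of the Fatou set $F(f_0)$ {\it persists} if each compact subset of $U$ lies in $F(f_n)$ for all large $n$.

\begin{thm}\label{local}
Let $f_n\to f_0$ in ${\rm Rat}_d$.

(1). A Siegel disk of $f_0$ persists if and only if {\rm(S)} holds.

(2). A Herman ring of $f_0$ persists if and only if {\rm(H)} holds.

(3). The immediate basins of a parabolic point of $f_0$ all persist if and only if {\rm(P)} holds.
\end{thm}

Part (1) has a quantitative form. Let $\Delta$ be a Siegel disk of period $p$, with linearizing map $\varphi:\D\to\Delta$. Define the {\it depth} and the {\it jump} of the sequence by
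$$\delta=\inf\{t\geq0;\ \varphi(\D(0,e^{-t}))\text{ persists}\},\qquad\beta=\lim_{\ell\to\infty}\limsup_{n\to\infty}B_\ell(\lambda_n),$$
where $\beta=+\infty$ if $|\lambda_n|>1$ infinitely often. Each term of $B$ is non-negative and continuous at $\lambda_0$. So if $\beta$ is finite, then $B(\lambda_0)$ is finite and $\beta=\limsup_nB(\lambda_n)-B(\lambda_0)$. Also $\liminf_nB(\lambda_n)\geq B(\lambda_0)$, and therefore (S) is equivalent to $\beta=0$.

\begin{thm}\label{depth}
There is an absolute constant $C$ such that, in $[0,+\infty]$,
$$\frac{\beta}{12(2d^p-1)}\leq\delta\leq C\beta.$$
\end{thm}

We have not tried to optimize the constants.

Several parts of this picture have predecessors. For multipliers on the unit circle, the sufficiency of the convergence of Brjuno sums goes back to Risler \cite{Ri} and Avila--Buff--Ch\'eritat \cite{ABC}. Gumenuk \cite{Gu} gave a sufficient condition for attracting perturbations. For a constant sequence, the necessity of (S) and (H) says that rotation numbers of rational maps are Brjuno numbers. This conjecture of Douady was recently proved by Dudko--Luo--Zhang \cite{DLZ} for polynomials, and by Geyer \cite{Ge} and Okuyama \cite{Ok} for rational maps. The main new point here is the necessity of (S) and (H) for arbitrary sequences. On the parabolic side, Oudkerk's algorithm \cite{Ou}, \cite[\S3]{Wa} decides the fate of each basin from the gate structure and the indices, and Buff--Tan \cite{BT} gave a sufficient condition in terms of vector fields. Condition (P) is a closed form of the criterion which needs no genericity assumption, and we prove it directly.

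\vspace{5pt}
\noindent\textbf{Idea of the proof.}
Put the Siegel point at $\infty$, and measure the size of the disk by the Robin constants $\gamma_m$ of the union of the first $m$ preimages of a small disk around a finite pole. Suppose that the multiplier is extremely close to a root of unity of order $q$. Since there are at most $2d-2$ critical values, some polynomial quadratic differential of degree $O(q)$ is almost fixed by push-forward. It must then be tiny on the first preimages, and this forces a definite drop of $\gamma_m$. The drops add up to the tail of the Brjuno sum. If the Siegel disk persists, there is no room for them.

The use of push-forward is a quantitative version of Epstein's argument \cite{E}. Almost invariant quadratic differentials also drive one of the proofs in \cite{Ge}, and Green functions and Robin constants are used in \cite{Ok}. We need an estimate which is uniform in the map and allows attracting multipliers, and we prove it in full.

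\vspace{5pt}
\noindent\textbf{Structure of the paper.}
The linearization estimate behind the sufficiency of (S) and (H) is in \S\ref{lin}. The drop of the Robin constants is established in \S\ref{res}. Rotation domains are treated in \S\ref{rot}, and parabolic points in \S\ref{par}. The global theorems are deduced in \S\ref{proofs}.

\vspace{5pt}
\noindent\textbf{Notations.}
\begin{itemize}
\item $\D(a,r)$ is the open disk of center $a$ and radius $r$, and $\D=\D(0,1)$.
\item $C$ and $c$ are positive constants which may change from line to line.
\item Integrals over plane sets are taken with respect to Euclidean area.
\end{itemize}

\section{Linearization following R\"ussmann}\label{lin}

The proposition below is of the type proved in \cite{Ri}. We give a short proof covering disks and annuli together, by R\"ussmann's iteration with small steps \cite{Ru}. We use the inequality
\begin{equation}\label{div}
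|\lambda^j-1|\geq c\,\epsilon_k(\lambda)\qquad(0<|\lambda|\leq1,\ 1\leq j\leq2^k).
\end{equation}
To see it, write $\lambda=\omega e^x$ with $\omega^j=1$ and $|\Im x|\leq\pi/j$. Then $|e^{jx}-1|\geq c\min(1,|jx|)$, while $|\lambda-\omega|\leq\min(2,|x|)$.

Given $-\infty<y_-<y_+\leq+\infty$, let $S(y)=\{y_-+y<\Im z<y_+-y\}$.

\begin{pro}\label{kam}
There are absolute constants $C_0,\ell_0$ with the following property. Let $\ell\geq\ell_0$, let $\lambda=e^{2\pi i\alpha}$ with $\Im\alpha\geq0$, and assume that $Y=C_0(B_\ell(\lambda)+\ell2^{-\ell})$ is finite. Let $g(z)=z+\alpha+u(z)$, where $u$ is holomorphic and $1$-periodic on $S(0)$, and $|u|\leq2^{-6\ell}\epsilon_\ell(\lambda)$. Assume that either

(a). $y_+=+\infty$ and $u(z)\to0$ as $\Im z\to+\infty$; or

(b). $\alpha$ is real and $g$ has an orbit $(z_m)_{m\geq0}$ in $S(2Y)$ with $z_m/m\to\alpha$.

\noindent Then there is an open set $V$ with $S(2Y)\subset V\subset S(0)$ and $g(V)\subset V$.
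\end{pro}

\begin{proof}
Put $\eta_k=2^{-6k}\epsilon_k(\lambda)$. We first describe one step of level $k\geq\ell$. Suppose that $|u|\leq\eta\leq\eta_k$ on $S(y)$, and let $s=k2^{-k}$. Suppose that (a) holds, or that $\alpha$ is real and there is an orbit in $S(y+s)$ with $z_m/m\to\alpha$.

Each Fourier mode $u_je^{2\pi ijz}$ of $u$ is bounded by $\eta$ on $S(y)$, and by $\eta e^{-2\pi|j|s}$ on $S(y+s)$. In case (a), only modes with $j>0$ occur. Set
$$v(z)=\sum_{0<|j|\leq2^k}\frac{u_j}{\lambda^j-1}e^{2\pi ijz},\qquad h(z)=z-v(z).$$
By \eqref{div}, $|v|+|v'|\leq C2^{-4k}$ on $S(y)$. On $S(y+s)$, the modes with $|j|>2^k$ add up to at most $C\eta e^{-2\pi k}/s\leq C2^{-8k}\eta$. Hence
$$h(g(z))=h(z)+\alpha+u_0+e(z),\qquad|e|\leq C2^{-4k}\eta\ \text{ on }S(y+s).$$
In case (a), $u_0=0$. In case (b), summing this identity along the orbit gives $|u_0|\leq\sup|e|$.

If $\ell_0$ is large, then $h$ is univalent on $S(y)$ and moves points by less than $s$. So $h\circ g\circ h^{-1}$ is defined on $S(y+2s)$, where it differs from $z+\alpha$ by at most $2^{-k}\eta$. Property (a) is preserved, and an orbit is carried to an orbit with the same mean speed.

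Start with $k=\ell$. Repeat steps of level $k$ until the error is at most $\eta_{k+1}$, and then pass to level $k+1$. Level $k$ needs at most $C+Ck^{-1}\log(2/\epsilon_{k+1}(\lambda))$ steps. So the sum of all the losses $2s$ is at most $Y$, for a suitable $C_0$. Points move by at most $Y/2$ in total. In particular the orbit in (b) always stays in $S(Y)$, and every step is legitimate.

The compositions of the maps $h^{-1}$ are defined on $S(Y)$ and are within $Y/2$ of the identity. A limit $\Psi$ of these compositions satisfies $g(\Psi(z))=\Psi(z+\alpha)$. The set $V=\Psi(S(Y))$ contains $S(2Y)$ by Rouch\'e's theorem.
\end{proof}

\section{Controlling Robin constants near a resonance}\label{res}

Fix $d\geq2$, $L\geq2$ and $0<b<1<R$. Let $\mathcal K$ be the class of maps $f\in{\rm Rat}_d$ such that
\begin{itemize}
\item $f$ is $L$-Lipschitz in the spherical metric, and fixes $\infty$ with multiplier $\lambda$, where $0<|\lambda|\leq1$;
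\item $|f|>4R$ on $\D(0,2b)$;
\item for all $m\geq0$, the set $E_m=\bigcup_{i=0}^mf^{-i}(\overline{\D(0,b)})$ lies in $\overline{\D(0,R)}$.
\end{itemize}
The last property gives $\infty\in F(f)$, so $\lambda$ is not a root of unity. In this section $f\in\mathcal K$, and all constants depend only on $d,L,b,R$.

Let $\Omega_m$ be the component of $\C\setminus E_m$ containing $\infty$. Let $G_m$ be its Green function with pole at $\infty$, extended by $0$. If $\psi:(\D,0)\to(\Omega_m,\infty)$ is a universal covering, put
$$\gamma_m=\lim_{z\to\infty}\big(G_m(z)-\log|z|\big),\qquad r_m=\log|(1/\psi)'(0)|.$$
Both sequences are non-increasing, and $-\log R\leq r_m\leq\gamma_m\leq-\log b$. Write $\gamma_\infty=\lim\gamma_m$. Since $f^i(\Omega_{m+i})\subset\Omega_m$, the Lindel\"of principle gives
\begin{equation}\label{lindelof}
G_{m+i}\leq G_m\circ f^i.
\end{equation}

\begin{lem}\label{holder}
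There is $a\in(0,1)$ such that $G_m(z)\leq C\,{\rm dist}(z,E_m)^a$ for all $m\geq0$ and $z\in\mathbb C$.
\end{lem}

\begin{proof}
We adapt the proof that Julia sets are uniformly perfect \cite{MR}. Suppose that $x\in E_m$, that $\Lambda t\leq1$, and that the annulus $\{t<|z-x|<\Lambda t\}$ misses $E_m$. We claim that $\Lambda$ is bounded.

Let $U=\D(x,\sqrt\Lambda\,t)$. For $i\leq m$, the function $1/f^i$ is bounded by $1/b$ on the annulus. By its Laurent expansion, $f^i(\partial U)$ lies in a closed spherical disk $V_i$ of diameter $C/\sqrt\Lambda$, and we may take $V_0\supset U$. If $\Lambda$ is large, then $f^i(U)\subset V_i$ by induction. Indeed, $f^i(U)$ has diameter at most $LC/\sqrt\Lambda$ and its boundary lies in $V_i$. It cannot contain the complement of $V_i$, so it misses it.

Now choose $i\leq m$ with $|f^i(x)|\leq b$. The disk $\overline{\D(0,b)}$ meets $f^i(U)$ but not $f^i(\partial U)$. So it lies in $V_i$, which is absurd for large $\Lambda$.

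Thus the sets $E_m$ are uniformly perfect with a common constant. By Pommerenke's theorem \cite{Po}, $E_m\cap\overline{\D(x,t)}$ has capacity at least $ct$ for $x\in E_m$ and $t\leq1$. The standard estimate of harmonic measure then gives $\sup_{\D(x,t)}G_m\leq(1-c)\sup_{\D(x,2t)}G_m$. Iterate this, and use $G_m(z)\leq\log^+(|z|/b)$.
\end{proof}

In the next two statements, $q$ is a sufficiently large integer, $\omega$ is a primitive $q$th root of unity, and $M$ is an integer with
\begin{equation}\label{resonance}
M\geq\exp(q^{2/3}),\qquad|\lambda-\omega|\leq1/M.
\end{equation}
We put $s=q^{-1/2}$ and $D_j=\D(0,1-js)$. We write $X\lesssim Y$ for $X\leq e^{C\sqrt q}\,Y$. Powers of $q$ are absorbed by this notation, and a quantity $\lesssim1/M$ is smaller than any fixed power of $s$.

\begin{lem}\label{approx}
For some $m\in(M,2M]$, a universal covering $\psi:(\D,0)\to(\Omega_m,\infty)$ has the following properties.

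(1). There is a holomorphic map $g:(D_2,0)\to(\D,0)$ with $f\circ\psi=\psi\circ g$ and $|g(w)-\omega w|\lesssim1/M$.

(2). $\psi$ is univalent on $D_4$.

(3). $f(\D(0,2b))\subset\psi(\D(0,1/4))$, and $\psi(D_5)$ misses $\D(0,2b)$.

(4). $\gamma_{3M}\leq r_m+Cs^a$.
\end{lem}

\begin{proof}
(1). Choose $m\in(M,2M]$ with $r_{m-1}-r_m\leq\log(R/b)/M$. Let $\psi$ and $\psi_1$ be the universal coverings of $\Omega_m$ and $\Omega_{m-1}$ sending $0$ to $\infty$, whose reciprocals have positive derivative at $0$. There are maps $I,T:(\D,0)\to(\D,0)$ with $\psi_1\circ I=\psi$ and $\psi_1\circ T=f\circ\psi$. They satisfy $I'(0)=e^{r_m-r_{m-1}}$ and $T'(0)=\lambda I'(0)$.

By the Schwarz lemma, $1-I(w)/w$ and $1-T(w)/(\omega w)$ have non-negative real part. Both are $O(1/M)$ at $0$. Hence
$$|I(w)-w|+|T(w)-\omega w|\leq\frac{C}{M(1-|w|)}.$$
So $I$ is univalent on $D_1$ and $I(D_1)\supset D_2\supset T(D_2)$. Take $g=I^{-1}\circ T$. Note that for $i\leq q$ the iterate $g^i$ is defined on $D_3$, and $|g^i(w)-\omega^iw|\lesssim1/M$ there.

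(2). Let $h=1/\psi$. Then $|h|\leq1/b$, $h'(0)\geq1/R$, and $|h'|\leq1/(bs)$ on $D_1$. Consider the rational function $\Pi=\frac1q\sum_{i=0}^{q-1}\omega^{-i}/f^i$. On $D_3$,
$$\Pi(\psi(w))=\frac1q\sum_{i=0}^{q-1}\omega^{-i}h(g^i(w))=h'(0)w+O(e^{-3\sqrt q}).$$
Indeed, replacing $g^i(w)$ by $\omega^iw$ makes an error $\lesssim1/M$, and the resulting average keeps only the Taylor terms of $h$ of degrees $1,q+1,2q+1,\dots$ By Cauchy's estimate, $|(\Pi\circ\psi)'-h'(0)|<h'(0)/2$ on $D_4$. So $\Pi\circ\psi$ is injective on $D_4$, and hence so is $\psi$.

(3). Let $x$ be a point of $E_m$ of maximal modulus. The map $t\mapsto x/t$ sends $\D$ into $\Omega_m$. Lifting it and applying the Schwarz lemma, we get
\begin{equation}\label{lift}
x/t\in\psi\big(\overline{\D(0,|t|)}\big)\qquad(t\in\D).
\end{equation}
Since $|x|\leq R$, this gives the first assertion. If $w\in D_5$ and $|\psi(w)|<2b$, then $\psi(g(w))\in\psi(\D(0,1/4))$. By (2), $|g(w)|<1/4$, so $|w|<1/3$. The Schwarz lemma for $bh$ then gives $|\psi(w)|>3b$, a contradiction.

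(4). By \eqref{lift} there is $w_*\in\overline{D_5}$ with $\psi(w_*)=x/(1-5s)$. Let $|w|=|w_*|$. For some $i<q$ we have $|g^i(w)-w_*|\leq4/q$, so $|h(g^i(w))-h(w_*)|\leq Cs$. As $|h(w_*)|\geq1/(2R)$, it follows that $|f^i(\psi(w))-x|\leq Cs$. By \eqref{lindelof} and Lemma \ref{holder},
$$G_{3M}(\psi(w))\leq G_{m+i}(\psi(w))\leq G_m(f^i(\psi(w)))\leq Cs^a.$$
By (2), the function $G_{3M}(\psi(w))+\log|w|$ is subharmonic on $D_4$. Its value at $0$ is $\gamma_{3M}-r_m$, and the maximum principle gives (4).
\end{proof}

\begin{pro}\label{drop}
Under the assumption \eqref{resonance},
$$\gamma_{\lfloor\sqrt q\rfloor}-\gamma_{3M}\geq\frac{\log M}{(2d-1)q}-Cq^{-a/2}.$$
\end{pro}

\begin{proof}
Let $m,\psi,g$ be given by Lemma \ref{approx}. Put $N=2d-1$, $k=\lfloor\sqrt q\rfloor$, and $K_j=\C\setminus\psi(D_j)$ for $5\leq j\leq8$. Apply Koebe's theorems to $1/\psi$ on $D_4$. They show that the compact sets $K_j$ lie in a fixed disk, that $cs\leq|\psi'(w)|\leq C/s$ for $1/2\leq|w|\leq1-5s$, and that ${\rm dist}(K_7,\psi(\partial D_8))\geq cs^2$.

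{\it 1. An almost invariant polynomial differential.}

Let $\Theta=\Theta(w)dw^2$ be meromorphic on $D_5$, with $0$ as its only pole. Let $[\Theta]$ be the polynomial such that $\psi_*\Theta=([\Theta](z)+O(1/z))dz^2$ at $\infty$. For $z\in K_7$, Cauchy's formula gives
$$[\Theta](z)=-\frac1{2\pi i}\int_{\partial D_8}\frac{\Theta(w)\,dw}{\psi'(w)(\psi(w)-z)}.$$
Therefore
\begin{equation}\label{faber}
\sup_{K_7}|[\Theta]|\lesssim\sup_{\partial D_8}|\Theta(w)|.
\end{equation}
We take
$$\Theta=A(w^{-q})\frac{dw^2}{w^2},\qquad A(W)=\sum_{j=1}^Na_jW^j,\qquad P=[\Theta].$$
Then $\deg P\leq Nq$, and $f_*(P\,dz^2)=P_1\,dz^2$, where
$$P_1(z)=\sum_{f(y)=z}\frac{P(y)}{f'(y)^2}.$$
The function $P_1$ is rational. Its finite poles are simple and lie at critical values of $f$. There are at most $N-1$ critical values, and the residues are linear in $(a_1,\dots,a_N)$. So we can choose $A$, with $\max|a_j|=1$, such that $P_1$ is a polynomial.

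Near $\infty$, the branches of $f^{-1}$ tending to finite poles of $f$ contribute $O(|z|^{-2})$ to $P_1$. The branch fixing $\infty$ preserves differentials of the form $O(1/z)dz^2$, and corresponds under $\psi$ to $g^{-1}$. Hence $P_1=[g_*\Theta]$. By Lemma \ref{approx}(1), the map $g^{-1}$ and its derivative differ from those of $w\mapsto\overline\omega w$ by $\lesssim1/M$ on $D_5$. This rotation preserves $\Theta$, and $|w|^{-Nq}\lesssim1$ near $\partial D_8$. So \eqref{faber} yields
\begin{equation}\label{almost}
\sup_{K_7}|P|\lesssim1,\qquad\sup_{K_7}|P_1-P|\lesssim1/M.
\end{equation}

{\it 2. The polynomial $P$ is small on $E_k$.}

Let $K=K_6$ and $U=\D(0,2b)$. By Lemma \ref{approx}(3), $U\subset K$ and $U\cap f^{-1}(K)=\emptyset$. By Lemma \ref{approx}(1), the set $f^{-1}(K)\setminus K$ lies in the image under $\psi$ of an annulus of width $\lesssim1/M$ along $\partial D_6$. So it lies in $K_7$ and has area $\lesssim1/M$. Put
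$$\mu(z)=\sum_{f(y)=z}\frac{|P(y)|}{|f'(y)|^2}\geq|P_1(z)|,$$
so that $\int_X\mu=\int_{f^{-1}(X)}|P|$ for Borel sets $X$. By \eqref{almost}, there is $\eta\lesssim1/M$ with $\int_K|P_1-P|\leq\eta$ and
$$\int_K\mu+\int_U|P|\leq\int_{K\cup f^{-1}(K)}|P|\leq\int_K|P_1|+\eta.$$
Hence $\int_U|P|\leq\eta$ and $\int_K(\mu-|P_1|)\leq\eta$. It follows that
$$\int_{f^{-1}(X)}|P|\leq\int_X|P|+2\eta\qquad\text{for every Borel set }X\subset K.$$
For $i\leq k$ we have $f^i(\psi(D_6))\subset\psi(D_5)$, and so $f^{-i}(U)\subset K$. By induction, $\int_{f^{-i}(U)}|P|\leq(2i+1)\eta$.

If $i\leq k$ and $|f^i(z)|\leq b$, then $\D(z,cL^{-i})\subset f^{-i}(U)$. Since $L^{2k}\lesssim1$, the mean value inequality gives
\begin{equation}\label{small}
\sup_{E_k}|P|\lesssim1/M.
\end{equation}

{\it 3. The polynomial $P$ is not small on a curve close to $\partial K$.}

The function $\rho(w)=w^2\psi'(w)^2P(\psi(w))-A(w^{-q})$ is holomorphic on $D_4$, except for at most a simple pole at $0$. By \eqref{almost}, $|\rho|\lesssim1$ on $\partial D_7$. The maximum principle for $w\rho(w)$ gives a constant $C_1\geq8$ with
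$$|\rho(w)|\leq e^{C_1\sqrt q}\qquad(1/2\leq|w|\leq1-7s).$$
The polynomial $A(W)/W$ has at most $N-1$ zeros $\alpha_i$. So one of the $N$ numbers $\Lambda=2\cdot4^{N+j}e^{C_1\sqrt q}$, $0\leq j<N$, is such that no $|\alpha_i|$ lies in $(\Lambda/2,2\Lambda)$. For $|W|=\Lambda$ we then have $|W-\alpha_i|\geq\frac12\max(1,|\alpha_i|)$. If $a_*$ is the leading coefficient of $A$, then $|a_*|\prod_i\max(1,|\alpha_i|)\geq2^{-N}\max|a_j|=2^{-N}$. Thus
$$|A(W)|\geq4^{-N}\Lambda\geq2e^{C_1\sqrt q}\qquad(|W|=\Lambda).$$
Let $t=\Lambda^{-1/q}$, so that $1-Cs\leq t\leq1-7s$. We conclude that $1\lesssim|P(\psi(w))|$ on the circle $|w|=t$.

{\it 4. Conclusion.}

The Bernstein--Walsh inequality says that $|P|\leq e^{NqG_k}\sup_{E_k}|P|$. With \eqref{small} and Step 3, it gives
$$G_k(\psi(w))\geq\frac{\log M}{Nq}-Cs\qquad(|w|=t).$$
Since $\Omega_m\subset\Omega_k$, the function $G_k(\psi(w))+\log|w|$ is harmonic on $D_4$. Its value at $0$ is $\gamma_k-r_m$. Hence $\gamma_k-r_m\geq\frac{\log M}{Nq}-Cs$, and Lemma \ref{approx}(4) completes the proof.
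\end{proof}

\begin{pro}\label{sum}
Let $q_0$ be sufficiently large. If the distance from $\lambda$ to the roots of unity of order less than $q_0$ is at least $\exp(-2^{3\ell/4})$, then
$$B_\ell(\lambda)\leq12(2d-1)\big(\gamma_{\lfloor\sqrt{q_0}\rfloor}-\gamma_\infty\big)+C\big(q_0^{-a/2}+2^{-\ell/4}\big).$$
\end{pro}

\begin{proof}
Let $e_q>0$ be the distance from $\lambda$ to the primitive $q$th roots of unity. Call $q\geq q_0$ {\it resonant} if $e_q<\exp(-q^{3/4})$. For such $q$, the integer $M_q=\lfloor e_q^{-1/5}\rfloor$ satisfies \eqref{resonance}, and $\log(2/e_q)\leq6\log M_q$.

If $q<q'$ are both resonant, then $e_q+e_{q'}\geq4/(qq')$, so $e_q\geq(q')^{-2}$. This gives $3M_q\leq\lfloor\sqrt{q'}\rfloor$ and $q'\geq2q$. Hence the intervals $[\lfloor\sqrt q\rfloor,3M_q]$ do not overlap, and Proposition \ref{drop} yields
$$\sum_{q\text{ resonant}}\frac{\log M_q}{q}\leq(2d-1)\big(\gamma_{\lfloor\sqrt{q_0}\rfloor}-\gamma_\infty\big)+Cq_0^{-a/2}.$$

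The terms of $B_\ell(\lambda)$ with $\epsilon_k(\lambda)\geq\exp(-2^{3k/4})$ add up to at most $C2^{-\ell/4}$. For each other term, $\epsilon_k(\lambda)=e_q$ with $q_0\leq q\leq2^k$, and $q$ is resonant. The terms attached to one value of $q$ add up to at most $\frac2q\log(2/e_q)\leq\frac{12}q\log M_q$.
\end{proof}

\section{Continuity for rotation domains}\label{rot}

In this section we prove Theorem \ref{depth} and the first two parts of Theorem \ref{local}. Passing to an iterate, we assume that $p=1$. We use repeatedly that each repelling periodic point of $f_0$, and hence each point of $J(f_0)$, is a limit of points of $J(f_n)$.

\begin{proof}[Proof of Theorem \ref{depth}]
{\it 1. The upper bound.} Assume that $\beta<+\infty$. Conjugate $f_n$ by $\varphi$, and then by a translation tending to $0$ which moves the fixed point to the origin. Lift the result by $w=e^{2\pi iz}$. For any fixed $y_->0$, we obtain maps $g_n(z)=z+\alpha_n+u_n(z)$ on $\{\Im z>y_-\}$ with $e^{2\pi i\alpha_n}=\lambda_n$. The functions $u_n$ vanish at $+i\infty$ and tend to $0$ uniformly.

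Given $\epsilon>0$, choose $\ell\geq\ell_0$ so that $B_\ell(\lambda_n)+\ell2^{-\ell}\leq\beta+\epsilon$ for large $n$. Since $\epsilon_\ell(\lambda_n)\to\epsilon_\ell(\lambda_0)>0$, Proposition \ref{kam}(a) applies for large $n$. It gives a forward invariant open set containing $\{\Im z>y_-+2C_0(\beta+\epsilon)\}$. Its projection, together with $\zeta_n$, is an $f_n$-invariant open subset of $\Delta$. It lies in $F(f_n)$ by Montel's theorem. Letting $y_-,\epsilon\to0$, we get $\delta\leq4\pi C_0\beta$.

{\it 2. The lower bound.} Assume that $\delta<+\infty$. After conjugating by a convergent sequence of M\"obius maps, we have $\zeta_n=\zeta=\infty$ and $f_0(0)=\infty$. The point $0$ lies in a Fatou component of $f_0$ other than $\Delta$. Put $r=\log|(1/\varphi)'(0)|$.

For large $n$, let $U_n$ be the Fatou component of $f_n$ containing $\infty$, and let $\pi_n:(\D,0)\to(U_n,\infty)$ be a universal covering. By the Schwarz lemma, $|\lambda_n|\leq1$, the sets $\pi_n(\D(0,t))$ are forward invariant, and
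\begin{equation}\label{radius}
\liminf_n\log|(1/\pi_n)'(0)|\geq r-\delta.
\end{equation}
The maps $\pi_n$ omit $J(f_n)$, so they form a normal family. Their limits are non-constant by \eqref{radius}, and omit $J(f_0)$ by Hurwitz's theorem. So the limits take values in $\Delta$. Consequently, for each $t<1$, we have $\pi_n(\D(0,t))\subset\Delta$ for large $n$.

Choose $R>1$ so that $\{|z|>R/2\}\subset U_n$ for large $n$. As in \eqref{lift}, $\{|z|>R\}\subset\pi_n(\D(0,1/2))$. Choose $b<1$ so that $\overline{\D(0,2b)}$ misses $\Delta$ and $|f_0|>4R$ on it. Then, for a suitable $L$, the maps $f_n$ belong to $\mathcal K$ for large $n$. Moreover, for each $t<1$ and large $n$, the set $\pi_n(\D(0,t))$ lies in $\Omega_m(f_n)$ for all $m$. By \eqref{radius},
\begin{equation}\label{below}
\liminf_n\gamma_\infty(f_n)\geq r-\delta.
\end{equation}

The point $0$ is not exceptional for $f_0$, so its backward orbit accumulates at every point of $J(f_0)$. Given $\epsilon>0$, there is therefore $m$ such that every point of $J(f_0)$ is within $\epsilon$ of the finite set $\bigcup_{i\leq m}f_0^{-i}(0)$. This set lies in $E_m(f_n)$ for large $n$. By Lemma \ref{holder}, the Green function $G_m$ of $f_n$ is at most $C\epsilon^a$ on $\partial\Delta$. Comparing it with the Green function of $\Delta$, we get $\gamma_m(f_n)\leq r+C\epsilon^a$. Thus
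\begin{equation}\label{above}
\lim_{m\to\infty}\limsup_n\gamma_m(f_n)\leq r.
\end{equation}

Fix a large $q_0$. Since $\lambda_0$ is not a root of unity, Proposition \ref{sum} applies to $f_n$ for all large $\ell$ and $n$. Let $n\to\infty$, then $\ell\to\infty$, then $q_0\to\infty$. By \eqref{below} and \eqref{above}, we obtain $\beta\leq12(2d-1)\delta$.
\end{proof}

The disk $\Delta$ persists if and only if $\delta=0$, and (S) holds if and only if $\beta=0$. So Theorem \ref{local}(1) follows.

\begin{rmk}
{\rm If $1-|\lambda_n|\geq|\lambda_n-\lambda_0|^\kappa$ for a fixed $\kappa\geq1$, then (S) holds. Indeed, $\epsilon_k(\lambda_0)\leq3\epsilon_k(\lambda_n)^{1/\kappa}$, and $B(\lambda_0)$ is finite, so dominated convergence applies. On the other hand, let $p_n/q_n$ be reduced fractions converging to the rotation number, and let $\lambda_n=(1-e^{-q_n})e^{2\pi ip_n/q_n}$. Then $\beta\geq1/2$. So the Julia sets do not converge, although all the points $\zeta_n$ are attracting.}
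\end{rmk}

\begin{proof}[Proof of Theorem \ref{local}(2)]
Let $\psi_0:\{\rho_0^{-1}<|w|<\rho_0\}\to H$ be a conformal isomorphism conjugating $w\mapsto\lambda_0w$ to $f_0$, where $\lambda_0=e^{2\pi i\theta_0}$.

{\it 1. Sufficiency.} Assume (H), and let $E\subset H$ be compact. Use the coordinate $z$ given by $w=e^{2\pi iz}$. Choose a strip $S(0)$ whose projection is relatively compact in $H$, and $y>0$ such that the projection of $S(y)$ contains $E$ and the curves $\Gamma_n$. Let $g_n$ be the lift of $f_n$ close to $z+\theta_0$. Its orbits above $\Gamma_n$ satisfy $z_m/m\to\theta_n$, for a determination $\theta_n\to\theta_0$ of the rotation number. Also $g_n(z)-z-\theta_n\to0$ uniformly on $S(0)$.

The jump of the sequence $(e^{2\pi i\theta_n})_n$ is zero. So we can fix $\ell$ such that the number $Y$ of Proposition \ref{kam} satisfies $2Y\leq y$ for large $n$. By case (b) of that proposition, $E$ lies in an $f_n$-invariant open subset of $H$ for large $n$. Hence $E\subset F(f_n)$.

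{\it 2. The perturbed maps have Herman rings.} Assume that $H$ persists. Let $\Gamma_0=\psi_0(\partial\D)$, and let $U_n$ be the Fatou component of $f_n$ containing $\Gamma_0$. For large $n$, the curve $\Gamma_0$ separates $J(f_n)$, so it is not contractible in $U_n$. The loop $f_n(\Gamma_0)$ is homotopic to $\Gamma_0$ in $U_n$. Thus $U_n$ is fixed, and no loop $f_n^k(\Gamma_0)$ is contractible in $U_n$. This excludes a Siegel disk. It also excludes an attracting or parabolic basin, where these loops would eventually lie in a disk or a petal. So $U_n$ is a Herman ring.

The annuli $U_n$ eventually contain each compact subset of $H$, and each point of $\partial H$ is a limit of points outside $U_n$. By the kernel theorem for annuli (see \cite[Chapter V]{Go}), there are conformal isomorphisms $\psi_n:\{\rho_n^{-1}<|w|<\rho_n\}\to U_n$ with $\rho_n\to\rho_0$ and $\psi_n\to\psi_0$ locally uniformly. They conjugate rotations $w\mapsto\lambda_nw$ to $f_n$, with $\lambda_n\to\lambda_0$. Put $\Gamma_n=\psi_n(\partial\D)$. It remains to prove that $B(\lambda_n)\to B(\lambda_0)<+\infty$. It suffices to prove this along some subsequence of any given subsequence.

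{\it 3. Reduction to a Siegel disk.} We use Shishikura's surgery \cite{Sh}. For $n=0$ and for large $n$, let $O_n$ be the Jordan domain bounded by $\Gamma_n$ which contains $\psi_n(\{\rho_n^{-1}<|w|<1\})$, and let $W_n=O_n\cup U_n$, where $U_0=H$. Since $\psi_n\to\psi_0$ near $\partial\D$, there are uniformly quasiconformal homeomorphisms $\chi_n:\D(0,\rho_n)\to W_n$, equal to $\psi_n$ for $|w|\geq1$ and converging locally uniformly to $\chi_0$. Define
$$g_n(z)=\begin{cases}\chi_n(\lambda_n\chi_n^{-1}(z))&\text{if }z\in W_n;\\ f_n(z)&\text{if }z\notin O_n.\end{cases}$$
The two formulas agree on the overlap. The maps $g_n$ are quasiregular and converge uniformly to $g_0$.

Give $W_n$ the complex structure transported by $\chi_n$, pull it back by the iterates of $g_n$, and use the standard structure elsewhere. This invariant structure has uniformly bounded dilatation, since $g_n$ is holomorphic outside $\overline{O_n}$. Let $\tau_n$ be its normalized straightening. Along a subsequence, $\tau_n$ converges to a quasiconformal map $\tau_0$. The rational maps $h_n=\tau_n\circ g_n\circ\tau_n^{-1}$ converge uniformly to $h_0=\tau_0\circ g_0\circ\tau_0^{-1}$, which is therefore rational of the same degree. The maps $\tau_n\circ\chi_n$ are conformal and conjugate $w\mapsto\lambda_nw$ to $h_n$.

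We claim that $\deg h_0\geq2$ and that $\tau_0(W_0)$ is a whole Siegel disk of $h_0$. Otherwise, $g_0$ is a bijection of some open set $V\supset\overline{W_0}$. Then $V\setminus\overline{O_0}$ is $f_0$-invariant, so it lies in $F(f_0)$. But it contains $\partial W_0\subset J(f_0)$, a contradiction.

Since $\tau_n\circ\chi_n\to\tau_0\circ\chi_0$, this Siegel disk persists for the sequence $(h_n)_n$. Theorem \ref{local}(1) gives $B(\lambda_n)\to B(\lambda_0)<+\infty$ along the subsequence.
\end{proof}

\section{Continuity for parabolic basins}\label{par}

Passing to an iterate and changing the coordinate affinely, we assume that $\zeta=0$, $f_0(z)=z+z^{\nu+1}+O(z^{\nu+2})$ and $D=\D(0,r)$. Then $X_n\to X_0=z^{\nu+1}+O(z^{\nu+2})$ uniformly on $\D(0,3r)$. Let $\Phi_n^w$ be the flow of $X_n$ at the complex time $w$. As $r$ is small, it is defined on $\D(0,2r)$ for $|w|\leq3$. The following lemma holds for $n=0$ and for large $n$, with uniform constants.

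\begin{lem}\label{buff}
There are holomorphic functions $u_n,H_n$ on $\D(0,2r)$ such that $f_n(z)=\Phi_n^{1+u_n(z)}(z)$, $|u_n|\leq C|X_n|$, $|H_n'|\leq C$, and
$$u_n=H_n\circ f_n-H_n+O(|X_n|^2)\quad\text{on }D.$$
\end{lem}

\begin{proof}
Write $\xi(z)=f_n(z)-z$ and $\kappa(x)=x/\log(1+x)$, so that $1/X_n=\kappa(\xi')/\xi$. Following \cite{PZ}, define $1+u_n(z)$ as the integral of $dz/X_n$ over the segment $[z,f_n(z)]$. Then $f_n(z)=\Phi_n^{1+u_n(z)}(z)$. For $0\leq t\leq1$ we have $\xi(z+t\xi(z))=\xi(z)\big(1+t\xi'(z)+O(|\xi(z)|)\big)$. Hence
$$1+u_n(z)=\int_0^1\frac{\kappa(\xi'(z))}{1+t\xi'(z)}\,dt+O(|\xi(z)|)=1+O(|\xi(z)|).$$
So $u_n/\xi$ extends to a bounded holomorphic function. Let $H_n$ be a primitive of it, and apply Taylor's formula.
\end{proof}

For each attracting direction $v$, $v^\nu=-1$, let $A_v$ be the corresponding immediate basin of $f_0$. Let $x_{n,v}$ be the trajectory of $X_n$ with $x_{n,v}(0)=rv$, and put
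$$V_{n,v}(k,W)=\{\Phi_n^w(x_{n,v}(k));\ |w|<W\}.$$
In the time coordinate $Z=\int dz/X_0\sim-1/(\nu z^\nu)$, the flow of $X_0$ acts by translations. By Lemma \ref{buff}, $f_0$ acts as $Z\mapsto Z+1+O(|Z|^{-1-1/\nu})$, and this error is summable along orbits in a petal. The usual flower picture \cite[\S10]{Mi} therefore gives the following facts, for small $r$.
\begin{itemize}
\item[(T1)] For $|\phi|\leq\pi/4$, the trajectory of $e^{i\phi}X_0$ enters $D$ transversally at $rv$, then stays in $D$ and tends to $0$.
\item[(T2)] A forward trajectory of $X_0$ which stays in $\overline D\setminus\{0\}$ equals $\Phi_0^w(x_{0,v}(t))$ for large $t$, for some $v$ and some constant $w$.
\item[(T3)] For each $W$, the closure of $V_{0,v}(k,W)$ lies in $A_v$ for large $k$. For each compact $E\subset A_v$, there is $W$ with $f_0^k(E)\subset V_{0,v}(k,W)$ for all large $k$.
\end{itemize}

Fix $W\geq1$. For large $n$, we have $|X_n|\leq C\epsilon^2$ and $|X_n'|\leq C\epsilon$ on $\D(0,3\epsilon)$. So if $\epsilon$ is small in terms of $W$ and $n$ is large, then for $|z|\leq\epsilon$ and $|w|\leq W+3$ the flow is defined, and
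\begin{equation}\label{flow}
|\Phi_n^w(z)-z|\leq\epsilon/4,\qquad|X_n(\Phi_n^w(z))-X_n(z)|\leq|X_n(z)|/2.
\end{equation}

\begin{lem}\label{shadow}
Let $W\geq1$, let $\epsilon$ be small in terms of $W$, and let $n$ be large. Write $x=x_{n,v}$. Let $1\leq k_0\leq k_1$ be integers with $x((0,k_1])\subset D$ and $|x|\leq\epsilon$ on $[k_0,k_1]$. If $|w|<W$, then
$$f_n^{k_1-k_0}\big(\Phi_n^w(x(k_0))\big)=\Phi_n^{w'}(x(k_1))\quad\text{for some }w'\text{ with }|w'-w|\leq1.$$
\end{lem}

\begin{proof}
By (T1), there are $t_0,\rho\in(0,1)$, depending only on $f_0$ and $r$, such that $\Phi_n^{w_0}(x(-t_0))\notin\overline D$ whenever $|w_0|<2\rho$. We claim that the sets $V_{n,v}(k,\rho)$, $k_0\leq k\leq k_1$, are pairwise disjoint. Otherwise $x(k)=\Phi_n^{w_0}(x(j))$ with $j<k$ and $|w_0|<2\rho$. The trajectories $t\mapsto x(t+k-j)$ and $t\mapsto\Phi_n^{w_0}(x(t))$ then agree on $[-t_0,j]$. So $x(k-j-t_0)\notin\overline D$, contrary to the assumption.

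By \eqref{flow}, the set $V_{n,v}(k,\rho)$ lies in $\D(0,2\epsilon)$ and contains a disk of radius $\rho|X_n(x(k))|/2$. Comparing areas, we get
$$\sum_{k=k_0}^{k_1}|X_n(x(k))|^2\leq C\epsilon^2.$$
Let $z_k=f_n^{k-k_0}(\Phi_n^w(x(k_0)))$, $w_{k_0}=w$ and $w_{k+1}=w_k+u_n(z_k)$. Suppose that $k<k_1$, and that $z_j=\Phi_n^{w_j}(x(j))$ with $|w_j-w|\leq1$ for $k_0\leq j\leq k$. Then $z_{k+1}=\Phi_n^{w_{k+1}}(x(k+1))$. By Lemma \ref{buff} and \eqref{flow},
$$w_{k+1}-w=H_n(z_{k+1})-H_n(z_{k_0})+O\Big(\sum_{j=k_0}^k|X_n(x(j))|^2\Big)=O(\epsilon).$$
The lemma follows by induction.
\end{proof}

We write $x_{n,v}\rightrightarrows x_{0,v}$ if $x_{n,v}$ is defined on $[0,+\infty)$ for large $n$ and converges uniformly there. Convergence on bounded intervals always holds.

\begin{pro}\label{basin}
The basin $A_v$ persists if and only if $x_{n,v}\rightrightarrows x_{0,v}$.
\end{pro}

\begin{proof}
Assume that $x_{n,v}\rightrightarrows x_{0,v}$, and let $E\subset A_v$ be compact. Take $W$ from (T3) and $\epsilon$ from Lemma \ref{shadow}. Fix $k_0$ such that, for large $n$, we have $|x_{n,v}|\leq\epsilon$ on $[k_0,+\infty)$ and $f_n^{k_0}(E)\subset V_{n,v}(k_0,W)$. By the lemma, all forward images of the open set $V_{n,v}(k_0,W)$ lie in $\D(0,2\epsilon)$. Hence $E\subset F(f_n)$.

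Conversely, assume that $A_v$ persists. Fix $\epsilon$ small enough for Lemma \ref{shadow} with $W=1$, and let $W'$ be large. Choose $k_0$ such that $|x_{0,v}|<\epsilon/2$ on $[k_0,+\infty)$ and the closure of $V_{0,v}(k_0,W')$ lies in $A_v$. For large $n$ and all $k\geq0$, the maps
$$w\mapsto f_n^k\big(\Phi_n^w(x_{n,v}(k_0))\big),\qquad|w|<W',$$
omit $J(f_n)$. This set contains three points whose mutual distances are bounded below. By Montel's theorem, the spherical derivatives of these maps are at most $C/W'$ for $|w|\leq2$. Let $z_k=f_n^{k-k_0}(x_{n,v}(k_0))$. By Lemma \ref{buff}, the spherical distance from $z_k$ to $z_{k+1}$ is at most $C/W'$ for all $k\geq k_0$.

Suppose that $x_{n,v}$ reaches the circle $|z|=\epsilon$ after time $k_0$, and let $k_1$ be the integer part of the first such time. Lemma \ref{shadow} and \eqref{flow} give $\epsilon/2\leq|z_{k_1}|\leq2\epsilon$. Hence $|f_n(z_{k_1})-z_{k_1}|\geq c\epsilon^{\nu+1}$ for large $n$. This is impossible if $W'$ was chosen large in terms of $\epsilon$. So $|x_{n,v}|<\epsilon$ on $[k_0,+\infty)$ for large $n$. As $\epsilon$ is arbitrarily small, $x_{n,v}\rightrightarrows x_{0,v}$.
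\end{proof}

A chord of $e^{i\phi}X_n$ of duration $T$ has {\it period} $\tau=Te^{i\phi}$, which is the integral of $dz/X_n$ along it. The residue of $dz/X_n$ at a fixed point $\sigma$ is $-\iota(f_n,\sigma)+O(1)$. Indeed, it is $1/\log f_n'(\sigma)$ at a simple fixed point, and $-\iota(f_n,\sigma)+m/2$ at a fixed point of multiplicity $m\geq2$. Close the chord by an arc of $\partial D$. If $S$ is the set of fixed points on either side of it, the residue theorem gives
$$|\Im\tau|=2\pi\Big|\Re\sum_{\sigma\in S}\iota(f_n,\sigma)\Big|+O(1).$$
It also gives $\tau=O(1)$ if one side contains no fixed point. If both sides contain fixed points, then the chord passes within $o(1)$ of $0$, and so $|\tau|\to\infty$. Therefore:
\begin{itemize}
\item[($\dagger$)] (P) fails if and only if, along a subsequence, there are chords whose periods satisfy $|\tau_n|\to\infty$ and $\sup|\Im\tau_n|<+\infty$.
\end{itemize}

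\begin{proof}[Proof of Theorem \ref{local}(3)]
By Proposition \ref{basin}, we must show that (P) holds if and only if $x_{n,v}\rightrightarrows x_{0,v}$ for all $v$.

Assume this convergence, and suppose that there are chords $c_n$ as in ($\dagger$), with periods $\tau_n=T_ne^{i\phi_n}$. Reversing them if necessary, we have $\phi_n\to0$. Along a subsequence, they converge locally uniformly to a forward trajectory of $X_0$ in $\overline D\setminus\{0\}$. Let $v$ and $w$ be given by (T2). Put $W=|w|+1+\sup|\Im\tau_n|$, and take $\epsilon<r/2$ as in \eqref{flow}. Fix a large $t_0$ such that $|x_{n,v}|\leq\epsilon$ on $[t_0,+\infty)$ for large $n$. Then $c_n(t_0)=\Phi_n^{w_n}(x_{n,v}(t_0))$ with $w_n\to w$. For $0\leq t\leq T_n-t_0$,
$$c_n(t_0+t)=\Phi_n^{w_n+it\sin\phi_n}\big(x_{n,v}(t_0+t\cos\phi_n)\big),$$
since both sides solve the same differential equation. By \eqref{flow}, $|c_n(T_n)|<2\epsilon<r$. This contradicts $c_n(T_n)\in\partial D$, so (P) holds.

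Conversely, assume that the convergence fails for some $v$. Along a subsequence, there are $\epsilon>0$ and $t_n\to+\infty$ with $x_{n,v}((0,t_n])\subset D$ and $|x_{n,v}(t_n)|\geq\epsilon$. In the metric $|dz/X_n|$, the radial segment from $x_{n,v}(t_n)$ to $\partial D$ has length less than a constant $W$. Let
$$\Sigma=\{\tau\neq0;\ |\arg\tau|<\pi/4,\ |\Im\tau|<W\}.$$
Suppose that no chord issued from $rv$ has its period in $\Sigma$. Following the flow along the rays of $\Sigma$, we obtain a holomorphic map $\Xi:\Sigma\to D$ with $\Xi'=X_n\circ\Xi$ and $\Xi(t_n)=x_{n,v}(t_n)$. It is a local isometry, and $\D(t_n,W)\subset\Sigma$ for large $n$. So the radial segment lifts to $\Sigma$, and its endpoint lies in $D$, which is absurd. Hence there are chords issued from $rv$ with periods $\tau_n\in\Sigma$. By (T1), $|\tau_n|\to\infty$, and (P) fails by ($\dagger$).
\end{proof}

\section{The proofs}\label{proofs}

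It remains to deduce Theorems \ref{main}, \ref{star} and \ref{cubic}.

\begin{proof}[Proof of Theorem \ref{main}]
Every Hausdorff limit of a subsequence of $(J(f_n))_n$ contains $J(f_0)$. So $J(f_n)\to J(f_0)$ if and only if every Fatou component of $f_0$ persists. If a component persists, then so do the components of its preimage, by the invariance of $F(f_n)$. By Sullivan's theorem and the classification of periodic components \cite[\S16]{Mi}, it is enough to consider attracting basins, parabolic basins and rotation domains. Attracting basins always persist \cite{D}. The other cases are settled by Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{star}]
We first show that (P) implies horocyclic convergence. We use the notations of \S\ref{par}. Let $\sigma_n\in D$ be a simple fixed point of $f_n$, and put $\tau_n^*=2\pi i/\log f_n'(\sigma_n)$. Then $\sigma_n$ is a center of $e^{i\phi}X_n$ for $\phi=\arg\tau_n^*$. By \cite[\S2]{PZ}, the closed trajectories around it in $\overline D$ all have period $\tau_n^*$, enclose no other fixed point, and the outermost one touches $\partial D$.

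This outermost trajectory separates $\sigma_n$ from another fixed point, so it passes within $o(1)$ of $0$. It therefore contains a chord of period $\tau_n=t_n\tau_n^*$, with $0<t_n\leq1$ and $|\tau_n|\to\infty$. By (P) and ($\dagger$), $|\Im\tau_n^*|\geq|\Im\tau_n|\to\infty$. Hence $|\Re\iota(f_n,\sigma_n)|\to\infty$, where $\iota(f_n,\sigma_n)=1/(1-f_n'(\sigma_n))$. With Theorem \ref{main}, this proves the first assertion and the ``only if'' part of the second.

Now let $(f_n)_n$ be a $*$-sequence which converges horocyclically. Apart from one exceptional point, the fixed points in $D$ all satisfy $\Re\iota\leq1/2$, or all satisfy $\Re\iota\geq1/2$. These real parts tend to infinity in absolute value, so they have the same sign for large $n$. For any $S\in\mathcal S_n$, either $S$ or its complement avoids the exceptional point. The sum of all the indices is bounded, since it tends to $\iota(f_0,\zeta)$. So (P) holds, and Theorem \ref{main} applies.
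\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
A polynomial has no Herman ring. By assumption, $f_0$ has no parabolic cycle, and its only Siegel disk is the one centered at $0$. So the criterion of Theorem \ref{main} reduces to (S) at $0$, where the multiplier of $f_n$ is $\lambda_n$.
\end{proof}

\end{document}
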